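\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ms}{\mathcal{M}^{sy}_3}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\la}{\lambda}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Limbs of the symmetric cubic locus]{Quasiconformal models for limbs of the symmetric cubic connectedness locus}
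\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every limb of the connectedness locus $\Ms$ of the family $p_c(z)=z^3-3c^2z$ is shown to be the image of a limb of the Mandelbrot set under a quasiconformal homeomorphism of the plane. This homeomorphism takes fibers of the Mandelbrot set to fibers of the projection $\pi$ of $\Ms$ onto its combinatorial model. Thus nontrivial fibers of $\pi$ contain only infinitely renormalizable parameters, and $\pi$ is a homeomorphism exactly when the Mandelbrot set is locally connected. The theorem on limbs holds for $z^{d+1}+az$ in every degree. In degree two it proves a conjecture of Branner and Fagella.
\end{abstract}

\maketitle

\section{Introduction}

The Mandelbrot set $\M_2$ is the usual standard of comparison for one-parameter families of polynomials. It maps monotonically onto a pinched disk \cite{Dou}, and the conjecture that $\M_2$ is locally connected (MLC) says that this map is a homeomorphism. Blokh, Oversteegen, Selinger, Timorin and Vejandla built such a model for the connectedness locus $\Ms$ of the polynomials $p_c(z)=z^3-3c^2z$. Their main result \cite[Theorem 8.1]{BOSTV} provides a monotone surjection $\pi:\Ms\to\M^{sy}_{3,comb}$, which is a homeomorphism provided that $\Ms$ is locally connected.

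We describe $\Ms$ and the fibers of $\pi$ without this hypothesis. The locus consists of the disk $|c|\le 1/\sqrt3$ and of limbs attached at the points $c_0$ for which $9c_0^4$ is a root of unity. Let $q$ be the order of this root. Theorem \ref{t:main} says that \emph{a quasiconformal homeomorphism of the plane takes the $\frac1{2q}$-limb of $\M_2$ onto the limb at $c_0$, and takes fibers of $\M_2$ to fibers of $\pi$}. Hence the fiber of $\pi$ through $c$ is a point unless $p_c$ is infinitely renormalizable, and $\pi$ is a homeomorphism if and only if MLC holds. Also, $\partial\Ms$ has zero area if and only if $\partial\M_2$ does. We do not prove that $\pi$ is a homeomorphism, which by the above would settle MLC.

The result comes from Theorem \ref{t:limbs} on the families $\la z(1+z)^d$, which are quotients of the families $z^{d+1}+az$: \emph{up to a quasiconformal homeomorphism of the plane, the $p/q$-limb of such a family depends only on the product $dq$}.

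The topological version of this statement is known. Branner and Douady \cite{BD} found the first case. Branner and Fagella \cite{BF1} showed that the $p/n$-limb of $\M_2$ is homeomorphic to the $0$-limb of the family with $d=n$. Buff \cite{Buff} showed that all limbs of the families $z^{d+1}+az$ are homeomorphic to limbs of $\M_2$; the equivalence with MLC could also be deduced from his theorem. Our main contribution is quasiconformality, on the whole limb and across its root.

Quasiconformality was conjectured by Branner and Fagella for their homeomorphisms between limbs of $\M_2$ with equal denominators (see the introduction of \cite{LP1}). In \cite{BF2} they extended these maps to neighborhoods of the limbs minus the roots, quasiconformally off the limbs. To our knowledge, Branner and Lyubich announced quasiconformality outside neighborhoods of the roots. Lyubich \cite{Lyu} proved that small copies of $\M_2$ are quasiconformal copies, away from the root in the satellite case. Lomonaco and Petersen showed that the natural homeomorphism between two satellite copies is not quasiconformal when the denominators differ \cite{LP1}, and that it is when they agree \cite{LP2}. The latter result is the part of the conjecture that concerns the satellite copy at the base of a limb. The case $d=1$ of Theorem \ref{t:limbs} gives the full conjecture.

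Sections \ref{s:limbs} and \ref{s:surgery} present the surgery of \cite{BD,BF1,BF2,Buff} in a form in which the dilatation does not depend on the parameter. In Sections \ref{s:deform} and \ref{s:qc} we multiply this dilatation by a complex number and show that the parameter space then undergoes a holomorphic motion. This strategy is due to Lyubich \cite{Lyu}. His theory of quadratic-like germs does not cover our maps, whose domains are pinched and touch the boundary of the range. We replace it by an index computation on a weighted space of quadratic differentials, for an operator familiar from the work of Thurston and Epstein. Section \ref{s:root} treats the root, and Section \ref{s:structure} returns to $\Ms$.

\section{Notation and preliminaries}

Basic polynomial dynamics is used as in \cite{Mil1,McM}. We write $\D_r=\{|z|<r\}$ and $\D=\D_1$, and abbreviate ``quasiconformal'' to ``qc''. For $d\ge1$ and $\la\ne0$ let
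$$g_\la(z)=\la z(1+z)^d .$$
The point $-1$ is mapped to the fixed point $0$, and the only critical point other than $-1$ is $\omega=-1/(d+1)$. Let $K_\la$ be the filled Julia set, and let $\Cc_d$ consist of $0$ and all $\la$ for which $K_\la$ is connected. This set is compact. It contains $\ol\D$, because a non-repelling fixed point requires an infinite bounded critical orbit.

The map $z\mapsto z^d/a$ semiconjugates $z^{d+1}+az$ to $g_\la$ with $\la=a^d$. In particular,
\begin{equation}\label{e:cover}
\Ms=\{c\mid 9c^4\in\Cc_2\}.
\end{equation}
For $d=1$ the map $g_\la$ is conjugate to $z^2+c$ with $c=\la/2-\la^2/4$.

We use standard facts on qc maps \cite{Ahl} without comment. Among them are the measurable Riemann mapping theorem with parameters, compactness, and the removability of points and quasiarcs. Call a qc homeomorphism $\phi$ of $\C$ \emph{normal} if it is conformal near $\infty$, $\phi(z)=z+O(1)$ there, and $\phi(0)=0$. If its Beltrami coefficient $\mu$ is supported in a fixed disk, then, locally uniformly in $z$, as $\|\mu\|_\infty\to0$,
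\begin{equation}\label{e:var}
\phi(z)=z+\int\mu\,k_z+O(\|\mu\|_\infty^2),\qquad
k_z(\xi)=\frac1\pi\Big(\frac1{z-\xi}+\frac1\xi\Big).
\end{equation}
All integrals are taken with respect to area.

\begin{theorem}[\cite{BR,Slo}]\label{t:motion}
A holomorphic motion of a subset of $\C$ over a disk extends to a holomorphic motion of $\C$. The maps of this motion are qc, and their Beltrami coefficients depend holomorphically on the parameter as elements of $L^\infty$.
\end{theorem}

\section{Limbs and sector maps}\label{s:limbs}

A \emph{type} is a pair $(d,p/q)$, where $p/q\in[0,1)$ is irreducible and the \emph{order} $n=dq$ is at least $2$. Fix a type and set $D=d+1$.

\subsection{The model}
Cut $\R/2\pi\Z$ into open arcs $I_1,\dots,I_q$ so that $|I_{j+1}|=D|I_j|$ and $I_{j+1}$ lies $p$ places after $I_j$. Then $D|I_q|=|I_1|+2\pi d$. So the arcs can be rotated to a position in which their endpoints form a cycle of $\theta\mapsto D\theta$, with $I_j$ mapped onto $I_{j+1}$ for $j<q$. Such positions differ by multiples of $2\pi/d$. We fix one and call its cycle the \emph{model cycle}. The other $n$ preimages of this cycle cut $I_q$ into consecutive arcs $J_0,\dots,J_n$. Each $J_i$ is mapped homeomorphically onto some $I_j$, and $J_0$, $J_n$ are mapped onto $I_1$.

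Let $\bC=\{\re\zeta>0\}/2\pi i\Z$ and $m(\zeta)=D\zeta$. For an arc $I=(\alpha,\beta)$ and $s\ge1$ define the trapezoid
$$T_s(I)=\{x+iy\mid 0<sx<|I|/4,\ \ \alpha+sx<y<\beta-sx\}.$$
Its boundary in $\bC$ is its \emph{roof}, which consists of two \emph{sides} and a \emph{top}. The points $i\alpha$, $i\beta$ are its \emph{tips}. Set $\bE_s=\bC\sm\bigcup_jT_s(I_j)$. The set $m^{-1}(\bE_s)\supset\bE_s$ is the complement of the trapezoids $T_s(I_j)$, $j<q$, and $T_s(J_i)$. We omit $s$ when $s=1$. Finally, set
$$\bV=T(I_q),\qquad \bA=\bV\sm\bigcup_i\ol{T(J_i)},$$
and let $a_i:\bV\to T(J_i)$ be the similarity with positive derivative $r_i$. The set $\bA$ is a Jordan polygon, and $r_0=r_n=D^{-q}$.

\subsection{Sector maps}
A \emph{B\"ottcher map} of $g_\la$ is a univalent map $\psi$ of a half-cylinder $\{\re\zeta>\rho\}\subset\bC$ onto a punctured neighborhood of $\infty$ with $\psi\circ m=g_\la\circ\psi$. It is unique up to translations by multiples of $2\pi i/d$. If $\la\in\Cc_d$, then $\psi$ extends to $\bC$. Otherwise it extends to a half-cylinder whose image contains $g_\la(\omega)$.

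Call $\psi$ \emph{admissible} if $\la\in\Cc_d$ or $\psi^{-1}(g_\la(\omega))\notin\bE$. The same condition then holds for $\bE_s$ with $s>1$ close to $1$, and successive lifting extends $\psi$ univalently over $m^{-1}(\bE_s)$.

\begin{definition}
Let $\Vc=\Vc(d,p/q)$ be the set of $\la$ with $|\la|>1$ for which there is an admissible B\"ottcher map $\psi_\la$ whose rays at the angles of the model cycle land at $0$. The \emph{limb} $L(d,p/q)$ is the union of $\Vc\cap\Cc_d$ and the \emph{root} $e^{2\pi ip/q}$.
\end{definition}

\begin{lemma}\label{l:V}
A parameter $\la\in\Cc_d\sm\ol\D$ lies in $\Vc$ if and only if $0$ has combinatorial rotation number $p/q$. The set $\Vc$ is open, and $\psi_\la$ is unique and holomorphic in $\la$. Locally in $\Vc$ and for $s$ close to $1$, the map $\psi_\la$ on $m^{-1}(\bE_s)$ extends to the tips, continuously in $(\la,\zeta)$. It sends the $q$ periodic tips to $0$ and the other $n$ tips to $-1$.
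\end{lemma}

\begin{proof}
Suppose that a union of cycles of rays, $k$ rays in all, lands at the repelling point $0$ and avoids $g_\la(\omega)$. As $g_\la$ is injective near $0$, the other $dk$ preimages of these rays land at $-1$. So their angles lie in just one of the $k$ arcs between the given angles. Each remaining arc is mapped homeomorphically onto an arc that is $D$ times longer. Hence every cycle of arcs passes through the exceptional one. It follows that there is only one cycle, and that up to a multiple of $2\pi/d$ it is the model cycle for its rotation number. This proves the first claim and the uniqueness of $\psi_\la$.

Let $\la\in\Vc$. Near a periodic tip, $\bE_s$ is a wedge around a ray that lands at $0$. After a slight decrease of $s$, Lindel\"of's theorem shows that $\psi_\la\to0$ in this wedge. Thus, near the tip, $\psi_\la$ is obtained from its restriction to a compact fundamental piece of the wedge by iterating the contracting branch of $g_\la^{-q}$ at $0$. On the rest of $\bE_s$ it is obtained by finitely many liftings that avoid the critical values. Both operations persist under perturbation and are holomorphic in $\la$. One more lifting takes care of the other tips.
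\end{proof}

Let $\la\in\Vc$. The $\psi_\la$-image of the roof of $T(I_j)$, together with $0$, bounds a Jordan domain $V_j$. Set $V=V_q$ and $A=\psi_\la(\bA)$. For $0<i<n$ the image of the roof of $T(J_i)$, together with $-1$, bounds a Jordan domain $U_i$. The images of the roofs of $T(J_0)$ and $T(J_n)$ both join $0$ to $-1$, and bound a Jordan domain $U_0$. Set $U=\bigcup U_i$, so that $A=V\sm\ol U$.

The components of $g_\la^{-1}(\bigcup V_j)$ are $V_1,\dots,V_{q-1},U_0,\dots,U_{n-1}$, and the degrees of $g_\la$ on them can be read off their boundaries. Hence the first return to $V$ defines a map
$$F=F_\la:U\to V,$$
the \emph{sector map}. It maps each $U_i$ with $i>0$ conformally onto $V$. On $U_0$ it equals $g_\la^q$ and has degree two, with critical point $\omega$. It extends continuously to $\ol U$, and $F\circ\psi_\la\circ a_i=\psi_\la$ on the roof of $\bV$. A point of $\ol V$ lies in $K_\la$ exactly when its $F$-orbit stays in $\ol U$. We write $V(\la)$ for $V$ when the parameter matters.

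\begin{lemma}\label{l:rigid}
Let $\la,\tilde\la\in\Vc$, and suppose that there is a $K$-qc homeomorphism $V(\la)\to V(\tilde\la)$ with boundary values $\psi_{\tilde\la}\circ\psi_\la^{-1}$. If $K=1$, then $\tilde\la=\la$. If $\la$ is fixed and $K\to1$, then $\tilde\la\to\la$.
\end{lemma}

\begin{proof}
Copy the map to each $V_j$ by means of the conformal iterates $V_j\to V$, and extend it by $\psi_{\tilde\la}\circ\psi_\la^{-1}$. The result is a $K$-qc homeomorphism of $\C$ that fixes $0$ and conjugates $g_\la$ to $g_{\tilde\la}$ on $\psi_\la(\bE)$. After a linear rescaling it is the identity if $K=1$, and it tends to the identity as $K\to1$. So the rescaled polynomial $g_{\tilde\la}$ equals, or tends to, $g_\la$ on an open set. The same then holds for the derivatives at $0$.
\end{proof}

Let $\kappa$ be a linearizing coordinate of $g_\la$ at $0$. Let $\Lambda(\la)$ be the increment of $\log\kappa$ from $z$ to $g_\la^q(z)$ along one of the rays landing at $0$. The function $\Lambda$ is holomorphic on $\Vc$ and has positive real part. Since the rotation number is $p/q$,
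\begin{equation}\label{e:log}
\la=\exp\big((\Lambda+2\pi ip)/q\big).
\end{equation}
Hence
$$u=\frac{2\pi i}{q\Lambda}$$
is a univalent map of $\Vc$ into the upper half-plane. The Yoccoz inequality takes the following form.

\begin{theorem}[\cite{Hub}]\label{t:yoc}
If $\la\in\Vc\cap\Cc_d$, then $|\Lambda(\la)-\log D|\le\log D$.
\end{theorem}

\section{Surgery}\label{s:surgery}

Fix two types of the same order $n$. Primes mark objects of the second type.

\begin{lemma}\label{l:theta}
There is a qc homeomorphism $\Theta:\bA\to\bA'$, which extends to $\partial\bA$ and to a locally bi-Lipschitz map between the roofs of $\bV$ and $\bV'$, such that $\Theta\circ a_i=a_i'\circ\Theta$ on the roof of $\bV$ for all $i$. Near each non-periodic tip, $\Theta$ conjugates the homothety with ratio $r_0$ about this tip to the homothety with ratio $r_0'$ about its image.
\end{lemma}

\begin{proof}
Define $\alpha>0$ by $r_0^\alpha=r_0'$. Let $\Theta$ be affine on the top of $\bV$. On each side, parameterized linearly by $x\in[0,1]$ starting at the tip, let it be $x\mapsto x^\alpha$. On the roof of $T(J_i)$ use $a_i'\circ\Theta\circ a_i^{-1}$. For $i=0,n$ the two definitions agree on their overlap, by the choice of $\alpha$.

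At a non-periodic tip $\bA$ has a right angle. In polar coordinates $\Theta$ has the form $r\mapsto c_\pm r^\alpha$ on its two edges. Extend it over a small corner by $re^{i\theta}\mapsto c(\theta)r^\alpha e^{i\theta}$, with $c$ smooth and positive. This map is qc and conjugates the homotheties. What remains of $\bA$ and $\bA'$ are piecewise smooth Jordan domains without cusps. The map between their boundaries is bi-Lipschitz, so it has a qc extension.
\end{proof}

Fix $\Theta$ and $k\in(0,1)$ such that the Beltrami coefficient of $\Theta$ is bounded by $k$, and set $K=(1+k)/(1-k)$. For $\la\in\Vc$ define a Beltrami coefficient $\mu_\la$ on $\C$ as follows. On $A$ it is the coefficient of $\Theta\circ\psi_\la^{-1}$. On $F^{-j}(A)$ it is the pullback of the latter by $F^j$. Elsewhere it is zero. Then $\|\mu_\la\|_\infty\le k$.

\begin{definition}
A \emph{marked conjugacy} from $\la\in\Vc$ to $\la'\in\Vc'$ is a homeomorphism $\ol V\to\ol{V'}$ that conjugates $F_\la$ to $F'_{\la'}$, equals $\psi'_{\la'}\circ\Theta\circ\psi_\la^{-1}$ on $A\cup\partial V$, and is qc in $V$ with Beltrami coefficient $\mu_\la$.
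\end{definition}

The inverse of a marked conjugacy is a marked conjugacy with respect to $\Theta^{-1}$.

\begin{theorem}\label{t:surgery}
For every $\la\in\Vc$ there is a unique $h(\la)\in\Vc'$ with a marked conjugacy $\varphi_\la$ from $\la$ to $h(\la)$. The map $h:\Vc\to\Vc'$ is a bijection, and it takes $\Vc\cap\Cc_d$ onto $\Vc'\cap\Cc_{d'}$.
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{l:rigid}. Once existence is known, the same construction for $\Theta^{-1}$ gives the inverse of $h$. The last claim holds because $\varphi_\la$ preserves the property that the critical orbit stays in $\ol U$.

To prove existence, add to $\bE'$ a point $\infty$ and a single point $0$ that stands for all its tips. Take copies $X_1,\dots,X_{q'}$ of $\ol V$, each with the conformal structure $\mu_\la$. Glue $\partial X_j$ to the roof of $T(I_j')$ by $\Theta\circ\psi_\la^{-1}$ followed by the similarity $\bV'\to T(I'_j)$. This gives a topological sphere $\Sigma$. Away from $0$ the gluing maps are locally bi-Lipschitz maps between piecewise analytic arcs without cusps, so they extend locally to qc maps. The measurable Riemann mapping theorem therefore makes $\Sigma\sm\{0\}$ a Riemann surface in which the seams are locally quasiarcs.

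Define $G:\Sigma\to\Sigma$ as $m'$ on $\bE'$ and as the identity $X_j\to X_{j+1}$ for $j<q'$. On $A\subset X_{q'}$ let $G=m'\circ\Theta\circ\psi_\la^{-1}$, with values in $\bE'$. On $U_i\subset X_{q'}$ let $G=F$, with values in the copy $X_j$ for which $m'(T(J'_i))=T(I'_j)$. By Lemma \ref{l:theta} these definitions match along the boundaries. By removability $G$ is holomorphic off $G^{-1}(0)$.

Near $0$ the map $G$ is a homeomorphism. Its iterate $G^{q'}$ acts as $F$ in each $X_j$ and as an expanding homothety in each wedge of $\bE'$. So iterates of its local inverse converge uniformly to $0$. They produce infinitely many disjoint annuli of equal modulus around $0$. Hence $0$ is a puncture, $\Sigma$ is the Riemann sphere, and $G$ is a polynomial of degree $d'+1$ with a repelling fixed point at $0$.

The only other zero of $G$ is the point $-1$ of $X_{q'}$. In the coordinate that places this point at $-1$ we have $G(z)=\la'z(1+z)^{d'}$. The inclusion of $\bE'$ is a B\"ottcher map. It is admissible, as the image of the critical point $\omega\in X_{q'}$ is interior to $X_1$. So $\la'\in\Vc'$, and the identity $\ol V\to X_{q'}$ is a marked conjugacy.
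\end{proof}

The next lemma compares quotient tori, as in \cite{LP1}. We take the tori at $-1$, where both maps have $n$ sectors.

\begin{lemma}\label{l:torus}
The hyperbolic distance between $u(\la)$ and $u'(h(\la))$ in the upper half-plane is at most $\log K$.
\end{lemma}

\begin{proof}
In the local coordinate $(\kappa\circ g_\la)^{1/d}$ at $-1$, let $S$ be multiplication by $e^{\Lambda/d}$. Then $g_\la\circ S=g_\la^{q+1}$. By the definition of $\Lambda$, the map $S$ preserves the germ of each ray landing at $-1$. Hence, in each corner of $A$, it is the homothety with ratio $1/r_0$ in the coordinate $\psi_\la^{-1}$. It also preserves the germ of each $U_i$, where it is determined by $F\circ S=F\circ F$.

By Lemma \ref{l:theta}, $\varphi_\la$ conjugates $S$ to $S'$ near $-1$. It descends to a $K$-qc map between the tori with lattices generated by $2\pi i,\Lambda/d$ and by $2\pi i,\Lambda'/d'$. This map respects the generators, which are represented by a loop around $-1$ and by an arc of $\partial U_0$. The ratios of the generators are $nu$ and $nu'$, and the Gr\"otzsch inequality for tori gives the claim.
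\end{proof}

\section{Deformations of sector maps}\label{s:deform}

In this section and the next, the first type is $(n,0/1)$. Thus $U=g_\la^{-1}(V)$ and $F=g_\la|_U$.

For $|t|<1/k$ and $\la\in\Vc$ let $w_{t,\la}$ be the qc homeomorphism of $\C$ with coefficient $t\mu_\la$, normalized by $w_{t,\la}(0)=0$ and $w_{t,\la}(\psi_\la(\zeta))\sim e^\zeta$ as $\re\zeta\to\infty$. It is holomorphic in $t$. Set
$$\Psi_{t,\la}=w_{t,\la}\circ\psi_\la,\qquad f_{t,\la}=w_{t,\la}\circ g_\la\circ w_{t,\la}^{-1}.$$
We have $g_\la^*\mu_\la=\mu_\la$ off $\ol A$. So $f_{t,\la}$ is holomorphic off $w_{t,\la}(\ol A)$, and in particular near its repelling fixed point $0$. The coefficient $\psi_\la^*\mu_\la$ is determined by $\Theta$ and $m$. Hence \emph{the Beltrami coefficient of $\Psi_{t,\la}$ does not depend on $\la$}.

\subsection{Continuity}
The proof of the next lemma adapts an argument of Douady and Hubbard \cite{DH}.

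\begin{lemma}\label{l:cont}
The maps $f_{t,\la}$ and $\Psi_{t,\la}$ depend continuously on $(t,\la)$, uniformly on compact sets (tips included).
\end{lemma}

\begin{proof}
Let $(t_j,\la_j)\to(t,\la)$, and let $w$ be a subsequential limit of $w_{t_j,\la_j}$. It suffices to show that $w=w_{t,\la}\circ\chi$, where $\chi$ commutes with $g_\la$ and is the identity off $K_\la$. Off $K_\la$ we have $\mu_{\la_j}\to\mu_\la$ in measure, so the coefficient of $w$ there is $t\mu_\la$. Let $\sigma$ be the coefficient of $w$ on $K_\la$, extended by zero. It is $g_\la$-invariant, since $w\circ g_\la\circ w^{-1}$ is holomorphic on $w(U)$. We may assume that $\sigma\ne0$.

Suppose that $\la\notin\partial\Cc_n$. Then the Julia set moves holomorphically near $\la$. So there are uniformly qc maps $\xi_j\to\id$ with $\xi_j(K_\la)=K_{\la_j}$. For any neighborhood $N$ of $K_\la$ and large $j$ we have $K_\la\sm K_{\la_j}\subset\xi_j(N\sm K_\la)$. By area distortion, the area of $K_\la\sm K_{\la_j}$ tends to $0$. Thus $\mu_{\la_j}\to0$ in measure on $K_\la$, contrary to $\sigma\ne0$.

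Hence $\la\in\partial\Cc_n$. For $|\tau|<1/\|\sigma\|_\infty$ let $\chi_\tau$ have coefficient $\tau\sigma$ and fix $0$, $-1$, $\infty$. It conjugates $g_\la$ to some $g_{\la(\tau)}$, where $\la(\tau)\in\Cc_n$ is holomorphic in $\tau$. As $\la(0)\in\partial\Cc_n$, this function is constant. So $\chi_\tau$ restricts to one of the finitely many conformal automorphisms of the basin of $\infty$ that commute with $g_\la$. By continuity in $\tau$ this automorphism is the identity. Now $w$ and $w_{t,\la}\circ\chi_1$ have the same coefficient and normalization, so they coincide.
\end{proof}

\subsection{An index computation}
For the rest of the section fix $(t,\la)$, and drop these subscripts. Choose $1<s<s_1$ so that the admissibility condition and Lemma \ref{l:V} hold with $\bE_{s_1}$ near $\la$. We use the following notation.
\begin{itemize}
\item $W$ is the Jordan domain bounded by $0$ and the $\Psi$-image of the roof of $T_s(I_1)$, and $W^\flat=f^{-1}(W)\subset W$.
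\item $\Omega$ is the union of $\{\infty\}$ and the $\Psi$-image of the interior of $\bE_{s_1}$. It is a forward invariant domain containing the complement of $W\cup\{0\}$.
\item $O$ is the unbounded component of $\C\sm w(\ol A)$. It contains $0$, and hence $w(U_0)$.
\item $v=f(w(\omega))$ is the critical value. It lies in $W\sm\ol\Omega$.
\end{itemize}
The map $f:W^\flat\to W$ is proper and holomorphic. For a holomorphic function $Q$ on $W$ set
$$f_*Q(z)=\sum_{f(y)=z}\frac{Q(y)}{f'(y)^2},\qquad z\in W\sm\{v\}.$$

\begin{lemma}\label{l:index}
There is a function $X_0$ on $\C\sm\ol W$ with the following property. Let $\nu\in L^\infty(W)$ satisfy $\int\nu\,(Q-f_*Q)=0$ for all integrable holomorphic functions $Q$ on $W$. Then $z\mapsto\int\nu\,k_z$ is a constant multiple of $X_0$ on $\C\sm\ol W$.
\end{lemma}

\begin{proof}
The set $\Gamma=\ol{W^\flat}\cap\partial W$ is an arc through $0$. It consists of initial parts of the two sides of $\partial W$, and $f$ maps each part onto the whole side.

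Let $\kappa$ be a linearizing coordinate of $f$ at $0$, and let $0<\gamma<1$. Set $\varrho=|\kappa|^{-\gamma}$ near $0$. Extend $\varrho$ along the two sides by the rule $\varrho\circ f=|f'(0)|^{-\gamma}\varrho$, and then to a positive continuous function on $\ol W\sm\{0\}$. There is $\eta<1$ such that $\varrho\circ f\le\eta\varrho$ near $\Gamma$, that is, on $W^\flat\sm Z$ for some compact set $Z\subset W\cap\ol{W^\flat}$. The only possible singularity of $\varrho\circ f$ in $Z$ is $w(-1)$. Near this point $|f|$ is bounded below by a power of the distance to it, because qc maps are H\"older continuous. We take $\gamma$ so small that $\varrho\circ f$ is integrable there.

Let $\mathcal Q$ and $\mathcal Q_v$ be the Banach spaces of holomorphic functions on $W$ and on $W\sm\{v\}$, respectively, with $\|Q\|=\int|Q|\varrho<\infty$. Elements of $\mathcal Q_v$ have at most a simple pole at $v$, so $\mathcal Q$ has codimension one in $\mathcal Q_v$. A change of variables gives
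$$\|f_*Q\|\le\int_{W^\flat}|Q|\,\varrho\circ f\le\eta\|Q\|+C\max_Z|Q|.$$
Hence the operators $P_\tau Q=Q-\tau f_*Q$, $0\le\tau\le1$, are bounded from $\mathcal Q$ to $\mathcal Q_v$, and
\begin{equation}\label{e:LY}
(1-\eta)\|Q\|\le\|P_\tau Q\|+C\max_Z|Q|.
\end{equation}
Each $P_\tau$ is injective, since $\int_W|f_*Q|\le\int_{W^\flat}|Q|<\int_W|Q|$ for $Q\ne0$. Restriction to $Z$ is a compact operator, so \eqref{e:LY} shows that each $P_\tau$ has closed range. The index is constant along a norm-continuous path of semi-Fredholm operators \cite[Chapter IV, \S5]{Kato}. Therefore the range of $P_1$, like that of $P_0$, has codimension one.

Let $\ell$ span the annihilator of this range. The functional $Q\mapsto\int\nu\,Q$ is bounded on $\mathcal Q_v$ and vanishes on the range, so it is a multiple of $\ell$. As $\gamma<1$, we have $k_z\in\mathcal Q$ for $z\notin\ol W$. Set $X_0(z)=\ell(k_z)$.
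\end{proof}

\subsection{Secants}
Consider sequences $t_j\to t$, $\la_j\to\la$ and $\tilde\la_j\to\la$. Objects associated with $(t_j,\la_j)$ get the subscript $j$. Those associated with $(t_j,\tilde\la_j)$ get a tilde as well. Set
$$B_j=\tilde\Psi_j\circ\Psi_j^{-1}.$$
This map is conformal in the interior of its domain $\Psi_j(m^{-1}(\bE_{s_1}))$. It satisfies $\tilde f_j\circ B_j=B_j\circ f_j$, it extends by $B_j(0)=0$, and $B_j(z)=z+O(1)$ at $\infty$. By Lemma \ref{l:cont}, $B_j-\id\to0$ uniformly.

Let $\delta_j$ be the infimum of the norms of the Beltrami coefficients of qc homeomorphisms $\phi$ of $\C$ such that
\begin{equation}\label{e:class}
\phi=B_j\ \text{ off }W_j,\qquad \phi(v_j)=\tilde v_j.
\end{equation}

\begin{lemma}\label{l:interp}
There are compact sets $Z_1\subset\Omega$, $Z_2\subset O$ and a constant $C$ such that $\delta_j\le C\varepsilon_j$ for large $j$, where
$$\varepsilon_j=\max_{Z_1}|B_j-\id|+\max_{Z_2}|\tilde f_j-f_j|.$$
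In particular, $\delta_j\to0$.
\end{lemma}

\begin{proof}
Choose $r>0$ so that $\ol\D_{3r}\subset O\sm\{v\}$ and $f$ is univalent and strictly expanding on this disk. Let $Z_2$ be the union of this disk and a small closed disk about $w(\omega)$. Then $\tilde v_j-v_j=O(\varepsilon_j)$. Let $\beta$, $\beta_j$, $\tilde\beta_j$ be the inverse branches of $f$, $f_j$, $\tilde f_j$ on $\D_{2r}$ that fix $0$. Let $S=\partial\D_r$, and choose $r'>0$ with $\beta(S)\cap\ol\D_{r'}=\varnothing$.

Take three smooth cutoff functions. The function $\chi_1$ has compact support in $\Omega$ and equals $1$ near the complement of $W\cup\D_{r'}$ in the sphere. The function $\chi_2$ is supported in a small disk about $v$ and equals $1$ near $v$. The function $\chi_3$ is supported in a thin neighborhood of $\beta(S)$ and equals $1$ near $\beta(S)$. Let $Z_1\subset\Omega$ be a compact neighborhood of the support of $\chi_1$. Set
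\begin{align*}
b_j&=\id+\chi_1\cdot(B_j-\id)+\chi_2\cdot(\tilde v_j-v_j),\\
e_j&=(1-\chi_3)\cdot b_j+\chi_3\cdot(\tilde\beta_j\circ b_j\circ f_j).
\end{align*}
By the Cauchy estimates, $e_j-\id=O(\varepsilon_j)$ in the $C^1$ norm. So for large $j$ the map $e_j$ is a diffeomorphism of $\C$ with Beltrami coefficient $O(\varepsilon_j)$. It sends $v_j$ to $\tilde v_j$. It equals $B_j$ off $W_j\cup\D_{r'}$, because the complement of $W_j$ is forward invariant and $B_j$ is a conjugacy on it. Moreover, $e_j\circ\beta_j=\tilde\beta_j\circ e_j$ on $S$.

Let $\phi=e_j$ outside $\beta_j(\D_r)$. Extend $\phi$ inside by $\phi\circ\beta_j=\tilde\beta_j\circ\phi$ and $\phi(0)=0$. This gives a qc homeomorphism with the same bound on the coefficient. Induction over the fundamental annuli shows that $\phi=B_j$ off $W_j$.
\end{proof}

The next theorem says that the family $\la\mapsto\Psi_{t,\la}$, so far only known to be continuous, has a complex tangent line at every point.

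\begin{theorem}\label{t:secant}
There is a holomorphic function $Y=Y_{t,\la}\not\equiv0$ on the interior of $\bE$ with the following property. For any sequences as above with $\la_j\ne\tilde\la_j$, there are $c_j\in\C\sm\{0\}$ such that a subsequence of $(\tilde\Psi_j-\Psi_j)/c_j$ converges to $Y$ locally uniformly.
\end{theorem}

\begin{proof}
For large $j$ let $\phi_j$ satisfy \eqref{e:class} and have a coefficient $\sigma_j$ of norm $\delta_j$; it exists by compactness. Since $\phi_j(v_j)=\tilde v_j$, the map $\phi_j|_{W_j}$ lifts to each component of $W_j^\flat$, and the lift can be chosen to agree with $B_j$ on the boundary. Extend these lifts by $B_j$. We obtain a qc homeomorphism $\phi_j^\flat$ of $\C$ with
\begin{equation}\label{e:lift}
\tilde f_j\circ\phi_j^\flat=\phi_j\circ f_j .
\end{equation}
Its coefficient is $f_j^*\sigma_j$ on $W_j^\flat$ and zero elsewhere. Both $\phi_j$ and $\phi_j^\flat$ are normal.

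If $\delta_j=0$, then both maps are the identity and $\tilde f_j=f_j$. In that case $\tilde w_j^{-1}\circ w_j$ conjugates $g_{\la_j}$ to $g_{\tilde\la_j}$. It is conformal near $\infty$, hence in the basin of $\infty$, and its coefficient vanishes on $K_{\la_j}$. So it is linear and $\la_j=\tilde\la_j$, a contradiction. Thus $\delta_j>0$.

\emph{Step 1: a subsequence of $(B_j-\id)/\delta_j$ converges in $\Omega$.} By \eqref{e:var}, $\phi_j-\id$ and $\phi_j^\flat-\id$ are $O(\delta_j)$. So, locally uniformly, $B_j-\id=O(\delta_j)$ off $\ol{W^\flat}$. By \eqref{e:lift}, also $\tilde f_j-f_j=O(\delta_j)$ locally uniformly off $w(\ol A)$. A point $z\in\Omega\cap\ol{W^\flat}$ lies in $w(U)$ and is not critical. The identity
\begin{equation}\label{e:diff}
\tilde f_j\circ B_j-\tilde f_j=(B_j-\id)\circ f_j+(f_j-\tilde f_j)
\end{equation}
shows that if $B_j-\id=O(\delta_j)$ near $f(z)$, then the same holds near $z$. Every orbit in $\Omega$ leaves $\ol{W^\flat}$, so the bound holds locally uniformly in $\Omega$. Pass to a subsequence with $(B_j-\id)/\delta_j\to X$.

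\emph{Step 2: $X\not\equiv0$.} Suppose that $X\equiv0$. Then \eqref{e:diff} gives $(\tilde f_j-f_j)/\delta_j\to0$ off $w(\ol V)$. These functions are locally bounded in $O$, so by Vitali's theorem they tend to $0$ in $O$. Hence $\varepsilon_j=o(\delta_j)$, contrary to Lemma \ref{l:interp}.

\emph{Step 3: $X$ is a multiple of $X_0$.} We may assume that $\sigma_j/\delta_j\to\nu$ in the weak-$*$ topology of $L^\infty$. The boundaries of $W$ and $W^\flat$ have zero area. So $\nu\in L^\infty(W)$, and $f_j^*\sigma_j/\delta_j\to f^*\nu$, as one sees by testing against continuous functions supported away from $\partial W^\flat$ and $w(\omega)$. Apply \eqref{e:var} to $\phi_j$ and $\phi_j^\flat$, both of which equal $B_j$ off $W_j$. For $z\notin\ol W$ we get
$$X(z)=\int\nu\,k_z=\int(f^*\nu)\,k_z=\int\nu\,f_*k_z .$$
Expansion at $z=\infty$ shows that the closed span of the functions $k_z$ in $L^1(W)$ contains all polynomials. By the Farrell--Markushevich theorem, polynomials are dense among the integrable holomorphic functions on a Jordan domain. As $f_*$ does not increase the $L^1$ norm, $\nu$ satisfies the assumption of Lemma \ref{l:index}.

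Thus $X=cX_0$ off $\ol W$, with $c\ne0$ and $X_0\not\equiv0$. Take $Y=X_0\circ\Psi$ and $c_j=c\delta_j$.
\end{proof}

\section{Quasiconformality of the surgery map}\label{s:qc}

\begin{theorem}\label{t:qc}
The map $h:\Vc(n,0/1)\to\Vc'$ is a $K$-qc homeomorphism. It is conformal in the interior of the limb.
\end{theorem}

\begin{proof}
For $\la'=h(\la)$ the map $C_{\la'}=w_{1,\la}\circ\varphi_\la^{-1}$ is conformal on $V'(\la')$. On the roof of $\bV$ it satisfies $C_{\la'}\circ\psi'_{\la'}\circ\Theta=\Psi_{1,\la}$.

\emph{Step 1: $h$ is a homeomorphism.} Apply Lemma \ref{l:interp} with $t_j=1$, $\la_j=\la$ and $\tilde\la_j\to\la$. Transport the resulting maps $\phi$ by $C_{h(\la)}$ and $C_{h(\tilde\la_j)}$. We obtain maps $V'(h(\la))\to V'(h(\tilde\la_j))$ as in Lemma \ref{l:rigid}, with dilatation tending to $1$. Hence $h(\tilde\la_j)\to h(\la)$. By invariance of domain, $h$ is a homeomorphism.

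\emph{Step 2: local charts.} Fix a closed disk $S$ in the interior of $\bE$. Given $(t_0,\la_0)$, choose $\zeta\in S$ with $Y_{t_0,\la_0}(\zeta)\ne0$. By Theorem \ref{t:secant} there are disks $\Delta\ni t_0$, $N\ni\la_0$ and a constant $C$ such that
$$\max_S|\Psi_{t,\tilde\la}-\Psi_{t,\la}|<C\,|\Psi_{t,\tilde\la}(\zeta)-\Psi_{t,\la}(\zeta)|$$
for $t\in\Delta$ and distinct $\la,\tilde\la\in N$. So the continuous map $\Phi_t(\la)=\Psi_{t,\la}(\zeta)$ is injective on $N$, and is a homeomorphism onto an open set. Call it a \emph{chart at time $t$}.

The inequality and Theorem \ref{t:secant} also show that $Y_{t,\la}(\zeta)\ne0$ throughout $\Delta\times N$. Hence, for any $\zeta_1\in S$,
$$\lim_{\tilde\la\to\la}\frac{\Psi_{t,\tilde\la}(\zeta_1)-\Psi_{t,\la}(\zeta_1)}{\Phi_t(\tilde\la)-\Phi_t(\la)}=\frac{Y_{t,\la}(\zeta_1)}{Y_{t,\la}(\zeta)}.$$
Thus the transition maps between charts at the same time are conformal. Charts at time $0$ are holomorphic in $\la$, by Lemma \ref{l:V}.

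\emph{Step 3: charts at time $1$ are $K$-qc.} Fix $\la_0$ and $R\in(1,1/k)$. Cover $\ol\D_R$ by finitely many disks $\Delta$ from Step 2, with a common $N$. Over each of them $\Phi_t\circ\Phi_{t_0}^{-1}$ is a holomorphic motion. Start at $t=0$ and pass from disk to disk. By Theorem \ref{t:motion}, all these charts are qc on $N$. By Step 2 their Beltrami coefficient $\beta_t\in L^\infty(N)$ depends only on $t$. It is holomorphic in $t\in\D_R$, has norm less than $1$, and vanishes at $t=0$. The Schwarz lemma gives $\|\beta_1\|_\infty\le1/R$. Since $\la_0$ and $R$ are arbitrary, the coefficient of any chart at time $1$ is bounded by $k$.

\emph{Step 4: $\Phi_1\circ h^{-1}$ is conformal.} Let $\la'=h(\la)$ vary near $\la_0'=h(\la_0)$. Extend the motion $\psi'_{\la'}\circ(\psi'_{\la_0'})^{-1}$ of $\psi'_{\la_0'}(\bE')$ to a holomorphic motion $\xi_{\la'}$ of $\C$. Consider the map that equals $C_{\la'}\circ\xi_{\la'}\circ C_{\la_0'}^{-1}$ on $w_{1,\la_0}(V(\la_0))$ and $\Psi_{1,\la}\circ\Psi_{1,\la_0}^{-1}$ elsewhere. The two formulas agree on the boundary. So this is a normal qc map whose coefficient is holomorphic in $\la'$. Therefore its values $\Psi_{1,\la}(\zeta)$, $\zeta\in S$, are holomorphic in $\la'$. Together with Step 3 this shows that $h$ is $K$-qc.

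Finally, let $\la$ vary near an interior point $\la_0$ of the limb. Extend the motion $\psi_\la\circ\psi_{\la_0}^{-1}$ of the whole basin of $\infty$ to a motion $\xi_\la$ of $\C$. The coefficient of $w_{1,\la}\circ\xi_\la$ is $\mu_{\la_0}$ in the basin and that of $\xi_\la$ on $K_{\la_0}$. Its normalization does not depend on $\la$. Hence $\Psi_{1,\la}(\zeta)$ is holomorphic in $\la$, and so is $h$.
\end{proof}

\section{Roots of limbs}\label{s:root}

The root is a boundary point of $\Vc$. To extend $h$ across it we enclose the limbs in quasidisks, starting with the type $(1,1/n)$.

Let $P_c(z)=z^2+c$, let $\psi_c$ be its B\"ottcher map, and let $c_*$ be the root of the $\frac1n$-limb of $\M_2$. Let $\Upsilon:\{\re\zeta>0\}\to\C\sm\M_2$ be the Douady--Hubbard covering, so that $c=\Upsilon(\zeta)$ means $c=\psi_c(\zeta)$.

\begin{theorem}[see \cite{Mil2,Tan}]\label{t:wake}
Exactly two parameter rays land at $c_*$, and their angles are the endpoints of $I_1$. The wake between them is the set of all $c$ for which the rays of the model cycle land together at a repelling fixed point. The multiplier of this point is $1-\sqrt{1-4c}$.
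\end{theorem}

We identify $c$ with $\la=1-\sqrt{1-4c}$, which is univalent near the closed wake. By Lindel\"of's theorem, $c_*$ and the $\Upsilon$-image of the roof of $T_s(I_1)$ bound a Jordan domain $\Wc_s$. It consists of $\Upsilon(T_s(I_1))$ and the limb without its root, so $\Wc_s\subset\Vc$.

The function $\Lambda$ is a continuous logarithm of $\la^n$ on $\Wc_1$, and so it extends continuously to $c_*$. Its value there is imaginary, hence zero by Theorem \ref{t:yoc}. Thus $u=2\pi i/(n\operatorname{Log}\la^n)$ near $c_*$. This formula extends $u$ to a conformal coordinate on a full neighborhood of $c_*$, with $u(c_*)=\infty$.

We need the Lavaurs theorem for a parabolic point with $n$ petals.

\begin{theorem}[\cite{Lav}; see also {\cite[\S7]{Shi}}, \cite{Oud}]\label{t:lav}
Let $\mathcal B$ be the Fatou component of $P_{c_*}$ containing $c_*$, and let $\Phi:\mathcal B\to\C$ be an attracting Fatou coordinate of $P_{c_*}^n$. For each sign $\pm$ there is an entire function $\Pi$ with $\Pi(x+1)=P_{c_*}^n(\Pi(x))$, mapping a left half-plane univalently onto a repelling petal, such that the following holds. If integers $N_j\to\infty$ and parameters $c_j\to c_*$ satisfy $N_j\mp u(c_j)\to\sigma\in\C$, then $P_{c_j}^{nN_j}\to\Pi(\Phi+\sigma)$ locally uniformly in $\mathcal B$.
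\end{theorem}

The use of this theorem to locate parameter rays goes back to Douady and Hubbard; compare \cite{Tan}.

\begin{lemma}\label{l:ray}
The endpoints of $I_1$ can be labeled $\vartheta_\pm$ so that, for every $y_0<\pi/(2n\log2)$,
$$u\big(\Upsilon(i\vartheta_\pm+2^{-nx})\big)=\pm x+O(1)\qquad\text{as }\re x\to+\infty,\ |\im x|\le y_0.$$
\end{lemma}

\begin{proof}
Fix a sign, and let $S$ be the strip $|\im x|<\pi/(2n\log2)$. Some ray of $P_{c_*}$, of angle $\theta$ and period $n$, lands at the parabolic point through the petal of Theorem \ref{t:lav} (see \cite[\S18]{Mil1}). Set $z(x)=\psi_{c_*}(i\theta+2^{-nx})$ for $x\in S$. The points $z(x+N)$, $N\ge0$, form a backward orbit of $P_{c_*}^n$ that tends to the parabolic point, locally uniformly in $x$. By connectedness they do so through the same petal for all $x$. Lifting by $\Pi$ gives a holomorphic function $a$ on $S$ with
$$\Pi\big(\Phi(c_*)-a(x)\big)=z(x),\qquad a(x+1)=a(x)+1.$$

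From now on $x$ lies far to the right in a closed substrip of $S$, which we shrink slightly when necessary. There $a(x)=x+O(1)$. Define $c(x)$ by $u(c(x))=\pm a(x)$. By Theorem \ref{t:lav},
$$P_{c(x+N)}^{nN}\big(c(x+N)\big)\to z(x)\qquad(N\to\infty)$$
locally uniformly. So $c(x)\notin\M_2$ for large $\re x$, and $c(x)=\Upsilon(b(x))$ with $b$ holomorphic. In B\"ottcher coordinates the limit relation reads
$$2^{nN}b(x+N)\to i\theta+2^{-nx}\pmod{2\pi i}.$$
Hence $\re b(x)\to0$, and differentiation gives $b'(x)=(2^{-nx})'(1+o(1))$ as $\re x\to\infty$. Integrating, we get $b(x)=i\vartheta+2^{-nx}(1+o(1))$ with $\vartheta$ real.

By Rouch\'e's theorem there is $\hat x=x+o(1)$ with $b(\hat x)=i\vartheta+2^{-nx}$. Therefore
$$u\big(\Upsilon(i\vartheta+2^{-nx})\big)=\pm a(\hat x)=\pm x+O(1).$$
In particular, the parameter ray of angle $\vartheta$ lands at $c_*$. The two signs give different rays, so Theorem \ref{t:wake} completes the proof.
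\end{proof}

\begin{theorem}\label{t:limbs}
If $dq=d'q'\ge2$, then there is a qc homeomorphism of $\C$ that maps $L(d,p/q)$ onto $L(d',p'/q')$ and root to root. It is conformal in the interior of the limb. Corresponding parameters other than the roots have qc conjugate sector maps.
\end{theorem}

\begin{proof}
We may assume that the first type is $(1,1/n)$. Compare both types with $(n,0/1)$. Theorem \ref{t:qc} gives a qc homeomorphism $H:\Vc\to\Vc'$ that matches the limbs without their roots and has the last two properties. By Lemma \ref{l:torus}, the hyperbolic distance between $u$ and $u'\circ H$ is bounded. Hence
\begin{equation}\label{e:close}
|u'\circ H-u|\le C\min(\im u,\ \im u'\circ H).
\end{equation}
In particular, $u'\circ H\to\infty$ at $c_*$. By \eqref{e:log}, $H$ tends there to the root of the second limb, which is not in $\Vc'$. So $H$ extends to an embedding of $\ol{\Wc_2}$. A qc map between bounded quasidisks extends to a qc homeomorphism of $\C$. Thus it suffices to show that $\partial\Wc_2$ and $H(\partial\Wc_2)$ are quasicircles.

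The roof of $T_2(I_1)$ is a polygonal arc. So there is a qc embedding $\iota$ of a thin strip $|\im x|<y_0$ into $T_{3/2}(I_1)$ that maps $\R$ onto this roof and has the form $\iota(x)=i\vartheta_\pm+e_\pm2^{\mp nx}$, with constants $e_\pm$, for large $\pm\re x$. Consider the qc embeddings
$$G_1=u\circ\Upsilon\circ\iota,\qquad G_2=u'\circ H\circ\Upsilon\circ\iota$$
of the strip into $\C$. By Lemma \ref{l:ray}, $G_1(x)-x$ is bounded. Then $\im G_1$ is bounded, and by \eqref{e:close} so is $G_2(x)-x$.

Let $G$ be either map, with $|G(x)-x|\le C_1$. We claim that
$$|G(x_2)-G(x_1)|\le C_2\,|G(x_3)-G(x_1)|$$
whenever $x_2$ lies between the real numbers $x_1$ and $x_3$. If $|x_3-x_1|\ge4C_1$, this holds with $C_2=3$. Otherwise the three points lie, after a translation, in a fixed compact subset of the strip. Embeddings of the strip into $\C$ with bounded dilatation are uniformly quasisymmetric on such a set, which proves the claim.

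By the Ahlfors three-point criterion, $G(\R)\cup\{\infty\}$ is a quasicircle. By \eqref{e:log}, the parameter is a locally conformal function of $u$ (or $u'$) along this curve, $\infty$ included. So the Jordan curves $\partial\Wc_2$ and $H(\partial\Wc_2)$ are locally quasiarcs, and hence quasicircles.
\end{proof}

For $d=d'=1$ the map between limbs is the one constructed by Branner and Fagella. Indeed, their map from the $\frac pn$-limb to $L(n,0/1)$ also straightens the first return map $F$, after a modification in the basin of $\infty$. At a postcritically finite parameter the two constructions give polynomials with the same embedded Hubbard tree, so they agree. Such parameters accumulate at every boundary point of the limb. Both maps are continuous on the limb and holomorphic in its interior, so they coincide by the maximum principle.

\section{The structure of $\Ms$}\label{s:structure}

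Let $X\subset\C$ be a full continuum. By \cite[Theorem 1]{BCO}, $\partial X$ has a \emph{finest} monotone map onto a locally connected continuum: every other such map factors through it. The \emph{fibers of $X$} are the topological hulls of the point preimages of the finest map, together with the remaining single points of $X$. By the construction in \cite[Theorem 8.1]{BOSTV}, the point preimages of $\pi$ are the fibers of $\Ms$.

Let $9c_0^4=e^{2\pi ip/q}$. By Theorem \ref{t:limbs}, $L(2,p/q)$ is a full continuum, and it omits $0$. So near it there is a univalent branch of $(\la/9)^{1/4}$ that sends the root to $c_0$. Denote the image of $L(2,p/q)$ by $L(c_0)$. By \eqref{e:cover} and Lemma \ref{l:V}, $\Ms$ is the union of $\ol\D_{1/\sqrt3}$ and the \emph{limbs} $L(c_0)$. The limbs are pairwise disjoint, each meets the disk only at its root, and their diameters tend to zero by Theorem \ref{t:yoc}. The set $\M_2$ is built in the same way from the closed main cardioid and its limbs.

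\begin{lemma}\label{l:fibers}
Let $X$ be $\Ms$ or $\M_2$. The non-degenerate fibers of $X$ are exactly the non-degenerate fibers of its limbs.
\end{lemma}

\begin{proof}
The set $\partial X$ is the union of a Jordan curve and the boundaries of the limbs. Let $\varphi$ be its finest map. Collapsing every limb to its root is a monotone map onto the Jordan curve. So each point preimage of $\varphi$ is a point or lies in one limb.

Let $L$ be a limb, and let $\varphi_L$ be the finest map of $\partial L$. Let $r:\partial X\to\partial L$ be the monotone retraction that sends everything outside $L$ to the root. Then $\varphi_L\circ r$ factors through $\varphi$. Conversely, $\varphi|_{\partial L}$ is monotone. Its image is locally connected, because $r$ descends to a retraction of $\varphi(\partial X)$ onto it. So $\varphi|_{\partial L}$ factors through $\varphi_L$. Thus $\varphi$ and $\varphi_L$ have the same point preimages in $\partial L$.
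\end{proof}

Call $p_c$ \emph{infinitely renormalizable} if, for arbitrarily large $N$, one of the maps $\pm p_c^N$ has a quadratic-like restriction around $c$ with connected Julia set.

\begin{theorem}\label{t:main}
The following holds.
\begin{enumerate}
\item Let $9c_0^4$ be a primitive $q$-th root of unity. There is a qc homeomorphism of $\C$ that maps the $\frac1{2q}$-limb of $\M_2$ onto $L(c_0)$ and is conformal in the interior of the limb. It maps the fibers of $\M_2$ in this limb onto the fibers of $\pi$ in $L(c_0)$. All fibers of $\pi$ outside the limbs are points.
\item If $c\in\Ms$ and $p_c$ is not infinitely renormalizable, then $\pi^{-1}(\pi(c))=\{c\}$ and $\Ms$ is locally connected at $c$.
\item The map $\pi$ is a homeomorphism if and only if $\M_2$ is locally connected.
\item The set $\partial\Ms$ has zero area if and only if $\partial\M_2$ has zero area.
\end{enumerate}
\end{theorem}

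\begin{proof}
(1) Apply Theorem \ref{t:limbs} to the types $(1,\frac1{2q})$ and $(2,p/q)$. The changes of parameter $1-\sqrt{1-4c}$ and $(\la/9)^{1/4}$ are univalent near the respective limbs. As the limbs are full continua, these changes agree on them with qc homeomorphisms of $\C$. A homeomorphism of the plane takes the fibers of a full continuum to the fibers of its image, so Lemma \ref{l:fibers} gives the rest.

(2) Suppose that the fiber through $c$ is not a point. By (1), $c$ corresponds to a parameter $\hat c$ in a non-degenerate fiber of $\M_2$. Every fiber of $\M_2$ lies in a point preimage of the map onto the pinched disk, since that map is monotone on $\partial\M_2$ and has a locally connected image. By the Yoccoz theorem \cite{Hub,Sch}, such a preimage is a point unless it consists of infinitely renormalizable parameters. So the quadratic map $g_\la$ with parameter $\hat c$ is infinitely renormalizable.

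For renormalizations of large period $N$, the cycle of small Julia sets avoids the fixed point $0$ \cite[Theorem 7.8]{McM}, and hence also $-1$. So near the small Julia set containing $\omega$ we have $g_\la^N=F^l$ with $l\ge N/(2q)$. Restrict this quadratic-like map to a small neighborhood of its filled Julia set. The conjugacy of sector maps carries it to a quadratic-like restriction of an iterate, of order at least $l$, of $9c^4z(1+z)^2$. The range of this restriction omits $0$. So it lifts under $z\mapsto-z^2/(3c^2)$ to a quadratic-like restriction around $c$ of the same iterate of $p_c$, up to sign. Thus $p_c$ is infinitely renormalizable.

If the fiber through $c$ is a point, then the $\pi$-preimages of small connected neighborhoods of $\pi(c)$ are small connected neighborhoods of $c$.

(3) If $\M_2$ is locally connected, then so is $\partial\M_2$, and all fibers of $\M_2$ are points. By (1), $\pi$ is injective. Conversely, let $\pi$ be injective. By (1) with $q=1$, the finest map of the boundary of the $\frac12$-limb is injective, so this boundary is locally connected. It contains the boundary of the primitive copy of $\M_2$ of period three, which is homeomorphic to $\partial\M_2$. Every subcontinuum of a locally connected boundary of a simply connected domain is locally connected \cite[\S61.II]{Kur}. Hence $\partial\M_2$ and $\M_2$ are locally connected.

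(4) Qc maps preserve sets of zero area. So if $\partial\M_2$ has zero area, then by (1) so does $\partial\Ms$. Conversely, if $\partial\Ms$ has zero area, then so does the boundary of the primitive copy used in (3). This copy is a qc image of $\M_2$ \cite{Lyu}.
\end{proof}

By part (1), results on the triviality of infinitely renormalizable fibers of $\M_2$ also carry over to $\pi$. This applies, for example, to the parameters of bounded type \cite{DL} and to those treated in \cite{KKL}.

\end{document}
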